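# On the integral excursion algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaitsgory, Lin and Reeves described the excursion algebra of a smooth variety over $\mathbb F_q$ with coefficients in $\overline{\mathbb Q}_\ell$. We show that their description persists modulo $\ell$ for all but finitely many $\ell$, and that the algebra has a model over $\mathbb Z[1/p]$ which is finite over each local Hecke algebra. To reach every $\ell\ne p$ we prove an automorphy theorem with torsion coefficients. It implies de Jong's conjecture, including the case $\ell=2$.

## Introduction

Let $X$ be a smooth variety over a finite field of characteristic $p$, and let $G$ be a split reductive group. The excursion algebra is the algebra of functions on the stack of arithmetic $G$-local systems on $X$. The main theorem of [GLR] (Theorem 3.7.2) says that, over $\overline{\mathbb Q}_\ell$, restriction to the geometrically semi-simple locus is an isomorphism on functions. In this paper we replace $\overline{\mathbb Q}_\ell$ by $\mathbb Z_\ell$.

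With a bound on ramification fixed, we prove the following.

1. For all but finitely many $\ell$, the derived excursion algebra over $\mathbb Z_\ell$ is classical and flat, with normal geometric fibers. The restriction theorem holds on both fibers (Theorem 4.1.1).

2. For every $\ell\neq p$, the classical excursion algebra over $\mathbb Z_\ell$ is finite over each local Hecke algebra. The restriction theorem holds modulo $\ell$ up to a universal homeomorphism (Theorem 2.3.2).

3. These algebras, for all $\ell\ne p$, are the base changes of one finitely generated $\mathbb Z[1/p]$-algebra (Theorem 5.1.2).

4. For $GL_n$ on an affine curve, the image of the global Hecke algebra is torsion-free and reduced, for every $\ell\neq p$ (Theorem 5.2.1).

5. On an affine curve, every local system over a complete local Noetherian ring with finite residue field of characteristic $\ell\ne p$ is automorphic (Theorem 1.1.2). Consequently de Jong's conjecture holds for every $\ell\ne p$ (Corollary 1.1.5).

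The exceptional primes in (1) cannot be removed; see Sect. 4.5.

### 0.1. Earlier work

**0.1.1.** The stack over $\overline{\mathbb Q}_\ell$ comes from [AGKRRV]. The characteristic zero versions of (1)–(3) are in [GLR], where the rational structure is obtained from [Dr]. For curves and $\ell>2$, Zhu [Zhu, Sect. 3.4] constructed the stack over $\mathbb Z_\ell$ from de Jong's conjecture, and our Sect. 2.1 follows his argument. Statements (1)–(3) are global counterparts of the results of [DHKM] for local fields.

**0.1.2.** De Jong [dJ] proved his conjecture in rank $\le 2$, by a converse theorem. Böckle and Khare [BK] treated representations with large residual image. Gaitsgory [Ga] proved the conjecture for $\ell\ne2$, using geometric Langlands. To our knowledge the case $\ell=2$ has remained open. We do not use [Ga].

Weights modulo large primes were studied by Cadoret [Cad] by means of ultraproducts, and uniform tameness of direct images by Orgogozo [Or]. Section 3 proves directly the statement of this kind that we need.

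### 0.2. The two mechanisms

**0.2.1.** The argument of [GLR] contracts the whole stack by an action of $\mathbb A^1$ that comes from weights. Modulo $\ell$ every Frobenius eigenvalue is a root of unity, so that construction is not available.

We contract locally instead. At each closed point of the stack we find a central cocharacter of the automorphism group that acts with negative weights on all directions normal to the semi-simple locus. Its existence depends on finitely many multiplicative relations among Weil numbers, and a large prime creates no new ones.

**0.2.2.** For (5) we run the converse theorem of Cogdell and Piatetski-Shapiro [CPS] with torsion coefficients, in the spirit of [dJ] and of the local argument of Helm and Moss [HM]. The difficulty is that automorphic functions on $GL_{n-1}$ modulo $\ell$ are not spanned by eigenforms. We therefore twist by a single representation with values in the entire integral Hecke algebra of $GL_{n-1}$. A supercuspidal condition at infinity ensures that this representation exists. Poles are then controlled by a Fitting ideal, and the root number by the Fourier transform.

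**0.2.3.** Some questions are left open. We do not determine the exceptional set in (1), and at those primes we control only the classical algebra. We do not know whether (4) holds for the whole algebra. We do not address [GLR, Conjecture 5.1.8] on the rationality of the action on automorphic functions.

### 0.3. Structure of the paper

Section 1 proves (5). Section 2 constructs the stack over $\mathbb Z_\ell$ and proves (2). Section 3 treats weights modulo $\ell$, and Section 4 uses them to prove (1). Section 5 proves (3) and (4).

### 0.4. Conventions and notation

**0.4.1.** Let $X_0/\mathbb F_q$ be a smooth, separated, geometrically connected variety, and $X$ its base change to $\overline{\mathbb F}_q$. Let $G$ be split connected reductive over $\mathbb Z$, with a closed embedding $G\subset GL_n$. We write $\mathrm{Fr}$ for geometric Frobenius, and $b^{\deg}$ for the geometrically trivial character with $\mathrm{Fr}\mapsto b$. For a closed point $x$ put $\mathcal H_x=\mathcal O(G)^G$, and put $\mathcal H_X=\bigotimes_x\mathcal H_x$. Their coefficient ring will be clear from the context.

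**0.4.2.** Tameness is tested on curves, as in [KS]. We bound ramification by fixing a finite étale Galois cover $X_0'\to X_0$ and allowing only local systems that become tame on $X'$. Every $\ell$-adic local system satisfies such a bound. Let
$$1\to\Gamma\to\mathrm{Weil}\to\mathbb Z\to 0$$
be the resulting quotient of the Weil group, and fix $\phi\in\mathrm{Weil}$ of degree $1$. Since wild inertia is pro-$p$, tameness and slopes can be read off from the semi-simplified reduction.

**0.4.3.** There is a smooth affine curve $C_0\to X_0$, over a finite extension of $\mathbb F_q$, whose Weil group maps onto a normal subgroup $\mathrm{Weil}_1\subset\mathrm{Weil}$ of finite index. To obtain it, apply the tame Lefschetz theorem [EK] to an alteration of $X'$ with a projective normal crossings compactification, and pass to a finite cover. The same construction shows that $\Gamma$ has finitely many topological generators $\gamma_1,\dots,\gamma_r$.

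## 1. Automorphy with torsion coefficients

This section is devoted to Theorem 1.1.2 and its corollaries.

### 1.1. Statement of the result

**1.1.1.** Let $X_0$ be an affine curve with function field $F$, adeles $\mathbb A$, and set of places at infinity $D$. Let $O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing $\mu_p$ and $q^{1/2}$. The Satake isomorphism identifies $\mathcal H_X$, for $GL_n$ over $O$, with the spherical Hecke algebra away from $D$.

Let $B$ be a complete local Noetherian $O$-algebra with finite residue field, and let $E:\pi_1(X_0)\to GL_n(B)$ be continuous. Evaluation at the elements $E(\mathrm{Fr}_x)$ defines $\theta_E:\mathcal H_X\to B$.

**Theorem 1.1.2.** *There are a compact open subgroup $K=K_D\times\prod_{x\notin D}GL_n(\mathcal O_x)$ and a function*
$$\Phi:GL_n(F)\backslash GL_n(\mathbb A)/K\to B$$
*such that some value of $\Phi$ is a unit, and $h\Phi=\theta_E(h)\Phi$ for all $h\in\mathcal H_X$.*

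**1.1.3.** We first draw the consequences. Pseudo-Eisenstein series span a dense subspace of $L^2(GL_n(F)\backslash GL_n(\mathbb A)/K)$ [MW, II.1.12], and only finitely many cuspidal data contribute, up to unramified twist. By [Laf], these data correspond to tuples $(\sigma_1,\dots,\sigma_s)$ of irreducible $\ell$-adic local systems on $X_0$, with determinants of finite order and total rank $n$. They are defined over a finite extension $O'$ of $O$.

The families $\bigoplus_j\sigma_j\otimes z_j^{\deg}$ give a homomorphism
$$\mathcal H_X\to\widetilde{\mathbb T}:=\prod_{(\sigma_j)}O'[z_1^{\pm1},\dots,z_s^{\pm1}].$$
It is finite, because $z_j^{\pm\deg x}$ is a unit multiple of an eigenvalue of $\mathrm{Fr}_x^{\pm1}$. Its kernel kills $L^2$, hence all delta functions, hence all functions with values in any $O$-module. As $\Phi$ takes a unit value,
$$\theta_E\text{ factors through the image of }\mathcal H_X\text{ in }\widetilde{\mathbb T}.\tag{1.1}$$

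**Corollary 1.1.4.** *(a) If $B$ is a domain of characteristic $\ell$, then over an algebraic closure of its fraction field, $E$ has the same semi-simplification as some $\bigoplus_j\bar\sigma_j\otimes b_j^{\deg}$.*

*(b) Fix a cover $X'$ and a bound on the rank. There is a finite set of cuspidal representations, independent of $\ell$ and with central characters of finite order, with the following property. Every geometrically irreducible Weil $\overline{\mathbb F}_\ell$-local system within these bounds is $\bar\sigma\otimes b^{\deg}$, with $\sigma$ attached to a member of the set.*

*Proof.* For (a), extend $\theta_E$ to $\widetilde{\mathbb T}$ by lying over. The images $b_j$ of the $z_j$ are units in a finite extension of $B$, so the characters $b_j^{\deg}$ are continuous. Now apply the theorems of Chebotarev and Brauer–Nesbitt.

For (b), part (a) gives $\sigma$. It is tame on $X'$, so its conductor is bounded. Twist it so that its determinant is trivial on a fixed idele of degree $1$. Only finitely many cuspidal representations remain, by Harder's finiteness theorem for cusp forms. ∎

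**Corollary 1.1.5** (de Jong's conjecture). *Let $Y_0$ be a normal variety over $\mathbb F_q$, and $\mathbb F$ a finite field of any characteristic $\ell\ne p$. Every continuous representation $\pi_1(Y_0)\to GL_n(\mathbb F((t)))$ has finite geometric monodromy.*

*Proof.* Shrink $Y_0$ to a smooth open subset and choose a stable lattice. The representation is tame on the cover that trivializes its reduction. By 0.4.3 the geometric image is topologically finitely generated, and it suffices to treat an affine curve. By Corollary 1.1.4(a), the image then has a unipotent subgroup of finite index, so it has finite exponent. A finitely generated linear torsion group is finite. Thus the image has a finite dense subgroup. ∎

### 1.2. A determinant of Frobenius

**1.2.1.** By Riemann–Roch, choose a regular function $f$ on $X_0$ with a pole of order $d_x$ at each $x\in D$, where $d_x>2$ is prime to $p$ and $d_x/2$ exceeds the slopes of $E$ at $x$. Let $\mathcal L(f)$ be its Artin–Schreier sheaf.

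The next lemma is a global form of the stability of local constants, due to Deligne and Henniart in characteristic zero. We use Laumon's local Fourier transforms [Lau, Sects. 2.3–2.4]; see [Ya] for their use with torsion coefficients.

**Lemma 1.2.2.** *Let $R$ be a finite local $O$-algebra of finite cardinality, and $j:U_0\hookrightarrow X_0$ a dense open subset. Let $\mathcal G$ on $U_0$ and $E_1,E_2$ on $X_0$ be lisse sheaves of free $R$-modules, with slopes $<d_x/2$ at each $x\in D$. Suppose that $E_1$ and $E_2$ have the same rank and determinant. Then for $y\in\mathbb F_q^\times$ the two free modules*
$$H^1_c(U,\mathcal G\otimes E_i\otimes\mathcal L(yf))$$
*have the same rank and the same determinant of Frobenius.*

*Proof.* All slopes of the coefficients at $x\in D$ equal $d_x$. So the other cohomology groups vanish, the modules are free, and their ranks agree by Grothendieck–Ogg–Shafarevich.

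The map $f:X_0\to\mathbb A^1$ is finite and tame at infinity. Hence $N_i=f_*(j_!\mathcal G\otimes E_i)$ has slopes $<1/2$ at $\infty$. Its Fourier transform $\widehat N_i$ is lisse on $\mathbb G_m$, and our modules are its stalks. Put $\delta=\det\widehat N_1/\det\widehat N_2$.

The local Fourier transform from $\infty$ to $0$ sends a slope $\lambda<1$ to $\lambda/(1-\lambda)$. So $\widehat N_i$ has slopes $<1$ at $0$, and $\delta$ is tame at $0$ by Hasse–Arf.

At $\infty$ we apply stationary phase. The point $\infty$ contributes nothing, since the slopes of $N_i$ there are $\le1$. Vanishing cycles commute with $f_*$ and with tensoring by the lisse sheaf $E_i$. So the decomposition group at $\infty$ acts on $\widehat N_i$ by a finite sum
$$\bigoplus_{x\in|X_0|}\operatorname{Ind}\,(V_x\otimes E_{i,x}).$$
Here $V_x$ is the module of vanishing cycles of $j_!\mathcal G\otimes\mathcal L(yf)$ at $(x,\infty)$. It does not depend on $i$, and it is free because the sum is. The determinant of the sum depends only on the rank and determinant of $E_i$.

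Thus $\delta$ is a tame character of $\pi_1(\mathbb P^1-\{0\})$ that kills $\mathrm{Fr}_\infty$. Hence $\delta=1$. ∎

### 1.3. Proof of Theorem 1.1.2, Step 1: two Fourier expansions

The case $n=1$ is class field theory. Put $m=n-1\geq1$, and embed $GL_m$ in $GL_n$ by $h\mapsto\operatorname{diag}(h,1)$. Let $N_m,N_n$ be the upper unipotent groups, and $P$ the group of matrices with last row $(0,\dots,0,1)$. Fix a nontrivial character $\psi:\mathbb A/F\to O^\times$.

**1.3.1.** Let $\eta$ be the Hecke character of $\mathcal L(f)$. For $x\in D$ choose a pro-$p$ Iwahori subgroup $J_x\subset GL_m(F_x)$ and an affine generic character $\chi_x^0$ of $J_x$ that agrees with $\psi$ on $J_x\cap N_m(F_x)$. This can be arranged by conjugating the standard pair by a diagonal matrix. For $m=1$ we mean a nontrivial character of $(1+\mathfrak p_x)/(1+\mathfrak p_x^2)$. Put
$$\chi_x=\chi_x^0\cdot(\eta_x\circ\det)^{-1}.$$

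In characteristic zero, an irreducible representation containing an affine generic character is supercuspidal. Its Langlands parameter is irreducible with Swan conductor $1$ [BH].

**1.3.2.** We lift the local data to characteristic zero. Let $\Omega$ be the quotient of $F^\times\backslash\mathbb A^\times$ by the subgroup of classes of degree zero killed by $\det E$. It is an extension of $\mathbb Z$ by a finite group. Let $\omega:\mathbb A^\times\to O[\Omega]^\times$ be the tautological character.

Let $\Lambda$ be the $O[\Omega]$-algebra generated by the entries of universal $n\times n$ matrices $\mathbf a_x$, for $x\notin D$, subject to $\det\mathbf a_x=\omega(\varpi_x)$. It maps to $B$ by $\omega\mapsto\det E$ and $\mathbf a_x\mapsto E(\mathrm{Fr}_x)$.

Choose an embedding $\overline{\mathbb Q}_\ell\hookrightarrow\mathbb C$ with $q^{1/2}>0$ and infinite relative transcendence degree. Then $\Lambda$ embeds in a finite product of copies of $\mathbb C$. We call the projections the *complex points* of $\Lambda$. Identities over $\Lambda$ may be checked at these points.

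**1.3.3.** For $x\notin D$, Shintani's formula gives a spherical Whittaker function $W_x:GL_n(F_x)\to\Lambda$ with Satake parameter $\mathbf a_x$. It takes the value $1$ at some diagonal matrix, which is the identity if $\psi_x$ is unramified.

For $x\in D$, we claim that the principal series $\omega_x\times1\times\dots\times1$ has a $\Lambda$-valued Whittaker function $W_x$ such that:

- $W_x$ transforms under $J_x$ by $\chi_x$;
- $W_x(1)$ maps to a unit of $B$.

Jacquet integrals stabilize over compact open subgroups of $N_n(F_x)$, so they are defined over $\Lambda$. A section with small support in the open cell gives a function $W^0$ with $W^0(1)$ a unit. Let $e$ be the projector for $(J_x,\chi_x)$. Up to a power of $p$, the functional $W\mapsto(eW)(1)$ is the pairing of $W|_P$ with a nonzero vector of $\text{c-Ind}_{N_n}^P\psi^{-1}$. This representation is irreducible over $\overline{\mathbb F}_\ell$ [Vi, Ch. III, §1]. So the functional is nonzero, modulo the maximal ideal of $B$, on some translate $gW^0$. Take $W_x=e(gW^0)$.

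**1.3.4.** Put $W=\prod_xW_x$, $\alpha_+=1$ and $\alpha_-=\left(\begin{smallmatrix}0&1\\1_m&0\end{smallmatrix}\right)$. Define
$$\Phi^\pm(g)=\sum_{\gamma\in N_m(F)\backslash GL_m(F)}W(\alpha_\pm\gamma g).$$
By the usual support condition for Whittaker functions, $h\mapsto W(\alpha_\pm hg)$ has compact support modulo $N_m(\mathbb A)$ on each fiber of $\deg\circ\det:GL_m(\mathbb A)\to\mathbb Z$. So these sums are finite.

The function $\Phi^+$ is left invariant under $P(F)$, and $\Phi^-$ under the transposed group ${}^tP(F)$. Both are invariant under the center $F^\times$. The Whittaker coefficient of $\Phi^+$ is $W$; see [CPS].

**Proposition 1.3.5.** *For $g\in GL_n(\mathbb A^D)$ we have $\Phi^+(g)=\Phi^-(g)$ in $B$.*

**1.3.6.** Let us deduce the theorem. Choose a principal congruence subgroup $K_D$ fixing $\prod_{x\in D}W_x$, and put $G'=K_D\times GL_n(\mathbb A^D)$. By block Gaussian elimination, each element of $GL_n(F)\cap G'$ is the product of an element of ${}^tP(F)\cap G'$ and an element of $F^\times P(F)\cap G'$. So the common restriction of $\Phi^\pm$ to $G'$, with values in $B$, is left invariant under $GL_n(F)\cap G'$.

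By weak approximation it extends to a left $GL_n(F)$-invariant function $\Phi$. This function has the required Hecke eigenvalues, because $W$ does.

Choose $g\in G'$ with $W(g)$ a unit in $B$. Since $N_n(\mathbb A)=N_n(F)(N_n(\mathbb A)\cap G')$, the Whittaker coefficient $W(g)$ is a $\mathbb Z[1/p,\mu_p]$-combination of values of $\Phi$. One of these values is therefore a unit.

### 1.4. Step 2: the universal twist

**1.4.1.** Fix $g$ as in Proposition 1.3.5. Let $S\supset D$ be a finite set of places outside which $\psi_x$ is unramified and $g_x\in GL_n(\mathcal O_x)$. Put $U_0=X_0-S$. For $x\in S-D$ choose an open pro-$p$ subgroup $J_x\subset GL_m(F_x)$ fixing $g_xW_x$. For $x\notin S$ put $J_x=GL_m(\mathcal O_x)$. Let $J=\prod J_x$, with the character $\chi=\prod_{x\in D}\chi_x$.

Fix an idele $z$ of degree $1$. Let $\mathcal C$ be the module of $O$-valued functions on $GL_m(F)z^{\mathbb Z}\backslash GL_m(\mathbb A)$ that transform under $J$ by $\chi^{-1}$. They are cuspidal by 1.3.1, so $\mathcal C$ is finite free over $O$. The Hecke operators outside $S$ generate a finite flat reduced $O$-algebra $\mathbb T\subset\operatorname{End}(\mathcal C)$.

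**1.4.2.** Let $\tau$ be a cuspidal representation that occurs in $\mathcal C$. By [Laf, VI.9, VII.5] it has an $\ell$-adic local system $\rho_\tau$ on $U_0$. Their local $L$- and $\varepsilon$-factors agree at all places, also after twisting by characters.

At $x\in D$ all slopes of $\rho_\tau\otimes\mathcal L(-f)$ equal $1/m$. Swan conductors are integers modulo $\ell$ as well, so $\bar\rho_\tau$ is absolutely irreducible. The traces of $\prod_\tau\rho_\tau$ lie in $\mathbb T$ by Chebotarev. Carayol's theorem [Car, Théorème 2] therefore gives a continuous representation
$$\rho:\pi_1(U_0)\to GL_m(\mathbb T)$$
that interpolates the $\rho_\tau$.

**1.4.3.** Put $T=q^{-s}$. For $\varphi\in\mathcal C$, with $\psi^{-1}$-Whittaker coefficient $W_\varphi$, set
$$I^\pm(\varphi)=\int_{GL_m(F)\backslash GL_m(\mathbb A)}\Phi^\pm(hg)\,\varphi(h)\,|\det h|^{s-1/2}\,dh,$$
$$\Psi^\pm(\varphi)=\int_{N_m(F_S)\backslash GL_m(F_S)}W_S(\alpha_\pm hg_S)\,W_\varphi(h)\,|\det h|^{s-1/2}\,dh.$$
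Give $J$ volume $1$. All volumes that occur are then powers of $p$, because $J_x$ is pro-$p$ for $x\in S$. So the integrals lie in $\Lambda((T))$ for the sign $+$, and in $\Lambda((T^{-1}))$ for the sign $-$. We extend them linearly in $\varphi$.

Unfolding and the unramified Rankin–Selberg computation give
$$I^\pm(\varphi)=\Psi^\pm(L^\pm\varphi),\tag{1.2}$$
where
$$L^+=\prod_{x\notin S}\det\big(1-T^{\deg x}\rho(\mathrm{Fr}_x)\otimes\mathbf a_x\big)^{-1},\qquad L^-=\prod_{x\notin S}\det\big(1-(qT)^{-\deg x}\rho(\mathrm{Fr}_x)^{-1}\otimes\mathbf a_x^{-1}\big)^{-1}.$$
These series have coefficients in $\mathbb T\otimes\Lambda$. It suffices to check (1.2) at complex points and for $\varphi\in\tau$, where it is classical.

**1.4.4.** At a complex point, let $\mu_{x,1},\dots,\mu_{x,n}$ be the inducing characters for $W_x$. For $\varphi\in\tau$, the local theory [JPSS, Theorems 2.7, 3.1] gives two facts.

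(i) The following are Laurent polynomials in $T$:
$$\Psi^+(\varphi)\prod_{x\in S,\,i}L_x(s,\rho_\tau\otimes\mu_{x,i})^{-1},\qquad \Psi^-(\varphi)\prod_{x\in S,\,i}L_x(1-s,\rho_\tau^\vee\otimes\mu_{x,i}^{-1})^{-1}.$$

(ii) As rational functions, $\Psi^-(\varphi)=\gamma_S\Psi^+(\varphi)$, where $\gamma_S=\prod_{x\in S,\,i}\gamma_x(s,\rho_\tau\otimes\mu_{x,i},\psi_x)$.

The signs in the local functional equations cancel in (ii), since the central character of $\tau$ is automorphic and unramified outside $S$.

### 1.5. Step 3: the functional equation

**1.5.1.** Put $\mathcal F=\rho\otimes E$, a lisse sheaf over $\mathbb T\otimes B$. It is totally wild at $D$. Hence the perfect complexes $R\Gamma_c(U,\mathcal F)$ and $R\Gamma(U,\mathcal F)$ are projective modules in degree $1$. Apply the trace formula with torsion coefficients (SGA 4½, *Fonctions L mod $\ell^n$*, Théorème 2.2) and Poincaré duality. After specializing $\Lambda\to B$, they give
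$$L^+=\det(1-T\,\mathrm{Fr}\mid H^1_c(U,\mathcal F)),\qquad L^-=\det(1-T^{-1}\mathrm{Fr}^{-1}\mid H^1(U,\mathcal F)).$$

**1.5.2.** We claim that $I^\pm(\varphi)$ become Laurent polynomials over $B$.

For $x\in S-D$, let $I_x$ be the inertia group. Let $M_x$ be the cokernel of $1-T^{\deg x}\,{}^t(\rho(\mathrm{Fr}_x)\otimes\mathbf a_x)$ on $(\rho^\vee)_{I_x}\otimes\Lambda^n[T^{\pm1}]$. Let
$$\mathfrak f\subset(\mathbb T\otimes\Lambda)[T^{\pm1}]$$
be the zeroth Fitting ideal of $\bigoplus_xM_x$.

Coinvariants and Fitting ideals commute with arbitrary base change. So at a complex point and at $\tau$, the ideal $\mathfrak f$ is generated by $\prod_{x\in S,\,i}L_x(s,\rho_\tau\otimes\mu_{x,i})^{-1}$; the factors at $D$ are $1$. By (i), $\Psi^+(u\varphi)\in\Lambda[T^{\pm1}]$ for every $u\in\mathfrak f$.

Since $H^2_c(U,\mathcal F^\vee(1))=0$, the map
$$H^1_c(U,\mathcal F)^\vee=H^1(U,\mathcal F^\vee(1))\to\bigoplus_{\bar x}H^1(I_{\bar x},\mathcal F^\vee(1))=\bigoplus_{\bar x}(\mathcal F^\vee)_{I_{\bar x}}$$
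is surjective. Here $\bar x$ runs over the geometric points of $S$. So $\bigoplus_x M_x\otimes_\Lambda B$ is a quotient of the cokernel of $1-T\,{}^t\mathrm{Fr}$ on $H^1_c(U,\mathcal F)^\vee[T^{\pm1}]$. That cokernel has Fitting ideal $(L^+)$.

Therefore, over $B$, the element $L^+$ is a finite $B$-linear combination of images of elements of $\mathfrak f$. By (1.2) this proves the claim for $I^+$. For $I^-$, replace $(\mathcal F,T)$ by $(\mathcal F^\vee,1/qT)$.

**1.5.3.** For $x\in S-D$, let $I'_x$ be the kernel of the $\ell$-adic tame character. The complex $R\Gamma(I_x,\rho)$ has the standard representative $\rho^{I'_x}\to\rho^{I'_x}$, with projective terms. Frobenius acts on the two terms by automorphisms $f_{0,x}$ and $f_{1,x}$. Put
$$\Delta_i=\prod_{x\in S-D}\det(1-T^{\deg x}f_{i,x}\otimes\mathbf a_x)\in(\mathbb T\otimes\Lambda)[T].$$
The triangle $R\Gamma_c(U,\mathcal F)\to R\Gamma(U,\mathcal F)\to\bigoplus R\Gamma(I_{\bar x},\mathcal F)$ gives, over $\mathbb T\otimes B$,
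$$\Delta_1L^+=\kappa\,\Delta_0L^-,\qquad\kappa:=\det(-T\,\mathrm{Fr}\mid H^1(U,\mathcal F)).\tag{1.3}$$

The same applies to the Weil sheaf $\rho\otimes(\omega\oplus1^m)$ over $\mathbb T[\Omega]$, with $\mathbf a_x$ replaced by $\mathbf a_x'=\operatorname{diag}(\omega(\varpi_x),1,\dots,1)$. Call the resulting monomial $\kappa'\in\mathbb T[\Omega][T]$. By duality and Lemma 1.2.2, applied to the finite quotients of $\mathbb T\otimes B$, *the image of $\kappa'$ over $B$ is $\kappa$*.

**1.5.4.** We claim that $\gamma_S\Delta_1/\Delta_0=\kappa'$ at each complex point and each $\tau$.

For $x\in S-D$ put $t=T^{\deg x}$. The definition of the $\gamma$-factor shows that
$$\gamma_x(s,\rho_\tau,\psi_x)\cdot\frac{\det(1-tf_{1,x})}{\det(1-tf_{0,x})}$$
is a monomial $ct^e$. So the contribution of $x$ to $\gamma_S\Delta_1/\Delta_0$ is $c^nt^{ne}(\det\mathbf a_x)^e$. It does not change when $\mathbf a_x$ is replaced by $\mathbf a'_x$.

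After this replacement, the functional equations of $L(s,\tau\otimes\omega)$ and $L(s,\tau)$ give $L^+=\gamma_SL^-$. Comparison with (1.3) for $\rho\otimes(\omega\oplus1^m)$ proves the claim.

By (i) and (ii), we obtain an identity of Laurent polynomials over $\Lambda$:
$$\Psi^-(\Delta_1\varphi)=\Psi^+(\kappa'\Delta_0\varphi).\tag{1.4}$$

**1.5.5.** Over $B$, the identities (1.2)–(1.4) give
$$I^+(\Delta_1\varphi)=\Psi^+(\kappa\Delta_0L^-\varphi)=\Psi^-(\Delta_1L^-\varphi)=I^-(\Delta_1\varphi).$$
By 1.5.2, $I^+-I^-$ is a linear map $\mathcal C\otimes B[T^{\pm1}]\to B[T^{\pm1}]$. It vanishes on the image of $\Delta_1$, so it is killed by the determinant of $\Delta_1$ on $\mathcal C\otimes B[T]$. This determinant has constant term $1$ and is not a zero divisor. Hence $I^+=I^-$.

Finally, let $\varphi$ be the sum of the left translates by $GL_m(F)z^{\mathbb Z}$ of the function $\chi^{-1}$ supported on $J$. The constant term of $I^\pm(\varphi)$ is $\Phi^\pm(g)$. This proves Proposition 1.3.5 and Theorem 1.1.2. ∎

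## 2. The stack of arithmetic local systems over $\mathbb Z_\ell$

From now on $X$ has any dimension. In this section $\ell\ne p$ is arbitrary.

### 2.1. The classical stack

**2.1.1.** For a $\mathbb Z_\ell$-algebra $R$, call $\rho:\mathrm{Weil}\to G(R)$ *continuous* if $\Gamma$ maps continuously into a finitely generated $\mathbb Z_\ell$-submodule of $M_n(R)$. Let $Z(R)$ be the set of continuous homomorphisms.

**Proposition 2.1.2.** *There is a quotient $A$ of $\mathbb Z_\ell[[\Gamma]]$, finite over $\mathbb Z_\ell$, through which $\Gamma$ acts in every continuous $\rho:\mathrm{Weil}\to GL_n(R)$. The functor $Z$ is a closed subscheme of $G^{r+1}_{\mathbb Z_\ell}$.*

*Proof.* First, $\Gamma$ has only finitely many $\phi$-invariant semi-simple representations of dimension $n$ over $\overline{\mathbb F}_\ell$. Indeed, their irreducible constituents on the curve $C$ of 0.4.3 are fixed by the $n!$-th power of its Frobenius. They lie in a finite list by Corollary 1.1.4(b). Frobenius reciprocity then bounds the constituents over $\Gamma$.

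Each corresponding residual determinant has a universal deformation ring [Ch, Sect. 3]. This ring is complete local Noetherian, and is topologically generated by coefficients of characteristic polynomials. Let $R^{ps}$ be the product of the largest quotients of these rings on which $\phi$ acts trivially.

We claim that $R^{ps}$ is finite over $\mathbb Z_\ell$. If not, it has a non-constant continuous map to some $\mathbb F[[t]]$. This gives a continuous $\phi$-invariant semi-simple representation of $\Gamma$ over a finite extension of $\mathbb F((t))$. On each absolutely irreducible constituent, $\phi^{n!}$ is implemented by a matrix normalizing the order spanned by $\Gamma$. That matrix is bounded modulo scalars. After rescaling it, the constituent extends to the arithmetic fundamental group over $\mathbb F_{q^{n!}}$. By Corollary 1.1.5, $\Gamma$ has finite image. So all its characteristic polynomials are constant, a contradiction.

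The Cayley–Hamilton quotient of $R^{ps}[[\Gamma]]$ is finite over $R^{ps}$ [WE, Proposition 3.6]. Let $A$ be the image of $\mathbb Z_\ell[[\Gamma]]$ in it.

Given $\rho$, choose elements $a_i\in\rho(\Gamma)$ that generate the $\mathbb Z_\ell$-span of $\rho(\Gamma)$. By Amitsur's formula, the coefficients of $\det(\sum t_ia_i)$ are integral over $\mathbb Z_\ell$. So the determinant of $\rho|_\Gamma$ is continuous and $\phi$-invariant, with values in a finite $\mathbb Z_\ell$-algebra. Hence it comes from $R^{ps}$, and $\rho|_\Gamma$ factors through $A$.

Finally, $Z$ is cut out in $G^{r+1}$ by the relations among the $\gamma_i$ in $A$ and by the relations expressing the action of $\phi$ on $A$. ∎

### 2.2. The derived structure

**2.2.1.** For an animated $\mathbb Z_\ell$-algebra $R$, let $\underline R=R\otimes_{\mathbb Z_\ell}\underline{\mathbb Z}_\ell$, a sheaf on the pro-étale site of $X$. Let $\mathbf Z(R)$ be the space of $G(\underline R)$-torsors with a Weil structure and a trivialization at the base point, whose reduction to $\pi_0R$ comes from $Z(\pi_0R)$.

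The last condition is stable under square-zero extensions. Indeed, the first cohomology of an ind-lisse sheaf is that of $\pi_1(X)$, and such extensions preserve tameness on $X'$. So $\mathbf Z$ inherits nilcompleteness and infinitesimal cohesiveness from $BG$. The tangent complex of $\mathbf Z/G$ at $\rho$ is
$$\mathrm T_\rho=\operatorname{fib}\big(\mathrm{Fr}-1:R\Gamma(X,\mathfrak g_\rho)\to R\Gamma(X,\mathfrak g_\rho)\big)[1].\tag{2.1}$$
It is perfect and commutes with base change, because $\Gamma$ acts on $\mathfrak g_\rho$ through a finite $\mathbb Z_\ell$-algebra $A'$, and $R\Gamma(X,A')$ is perfect over $A'$. By Lurie's criterion [TV, Appendix C], $\mathbf Z=\operatorname{Spec}\mathcal R$ is a derived affine scheme almost of finite type, with classical truncation $Z$.

**2.2.2.** For a coefficient ring $k$ over $\mathbb Z_\ell$, set
$$\mathrm{Exc}_k=R\Gamma(\mathbf Z_k/G,\mathcal O),\qquad\mathrm{Exc}^{cl}_k=\mathcal O(Z_k)^G.$$
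For $k=\overline{\mathbb Q}_\ell$ we recover the algebra of [GLR], for the components allowed by our ramification bound.

### 2.3. Finiteness and the semi-simple locus

**2.3.1.** Let $k$ be $\overline{\mathbb F}_\ell$ or $\overline{\mathbb Q}_\ell$. A homomorphism from $\Gamma$ or $\mathrm{Weil}$ to $G(k)$ is *semi-simple* if the tuple of images of the generators has closed orbit. This is $G$-complete reducibility. It passes to normal subgroups, and the reduced centralizer is reductive [BMR].

The map $G^r/\!/G\to GL_n^r/\!/GL_n$ is finite over any Noetherian base [Co]. Also, $A\otimes k$ has finitely many simple modules. So only finitely many classes of semi-simple $\sigma_\alpha:\Gamma\to G(k)$ extend to $\mathrm{Weil}$.

Let $Z^0_k\subset Z_k$ be the scheme-theoretic preimage of their orbits in $G^r_k$. Then
$$Z_k^0/G=\bigsqcup_\alpha\mathsf F_\alpha/G_\alpha.$$
Here $G_\alpha$ is the centralizer of $\sigma_\alpha$, and $\mathsf F_\alpha$ is the $G_\alpha$-torsor of possible images of $\phi$, on which $G_\alpha$ acts by conjugation.

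**Theorem 2.3.2.** *Let $\ell\ne p$.*

*(a) The algebra $\mathrm{Exc}^{cl}_{\mathbb Z_\ell}$ is finite over $\mathcal H_x$ for every closed point $x$.*

*(b) For $k=\overline{\mathbb F}_\ell$, the map $\mathrm{Exc}^{cl}_{\mathbb Z_\ell}\otimes k\to\prod_\alpha\mathcal O(\mathsf F_\alpha)^{G_\alpha}$ is finite and induces a universal homeomorphism of spectra.*

*Proof.* (a) Let $\rho$ be universal, and let $\mathcal H'$ be the image of $\mathcal H_x$. By Proposition 2.1.2 and Cayley–Hamilton, the $\mathcal H'$-span of $\rho(\mathrm{Fr}_x^{\mathbb Z}\,\Gamma)$ is a finite $\mathcal H'$-algebra. It contains $\rho(v)^{\deg x}$ for every $v\in\mathrm{Weil}$. So the coefficients of the characteristic polynomial of $\rho(v)$ are integral over $\mathcal H'$.

By [Do], these coefficients generate the image of $\mathcal O(GL_n^{r+1})^{GL_n}$, which is therefore finite over $\mathcal H'$. The ring $\mathcal O(G^{r+1})^G$ is finite over $\mathcal O(GL_n^{r+1})^{GL_n}$ by [Co]. The ring $\mathcal O(Z)^G$ is finite over $\mathcal O(G^{r+1})^G$ by [Ses].

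(b) Again by [Ses], the map is finite, and the $k$-points of the two spectra are the closed orbits in $Z_k$ and in $Z_k^0$. These coincide, since $\Gamma$ is normal in $\mathrm{Weil}$. ∎

## 3. Weights modulo $\ell$

In this section we show that, in a bounded family, the Frobenius eigenvalues modulo $\ell$ come from a finite set of Weil numbers.

### 3.1. Statement of the result

**3.1.1.** Fix embeddings $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$. A *Weil number of weight* $a\in\mathbb Q$, relative to a field with $q'$ elements, is a unit of $\overline{\mathbb Z}[1/p]$ whose complex absolute values all equal $q'^{a/2}$.

Consider a collection of Frobenius modules over the fields $\overline{\mathbb F}_\ell$, with $\ell$ varying. We say that it *has weights in* $I\subset\mathbb Q$ if, after discarding finitely many $\ell$, all eigenvalues are reductions of members of one finite set of Weil numbers with weights in $I$. Extracting roots shows that this notion is unaffected by a finite extension of the ground field.

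A *bounded family* on a smooth connected variety $Y_0$ is a collection of lisse Weil $\overline{\mathbb F}_\ell$-sheaves of bounded rank, all tame on one finite étale cover.

**Proposition 3.1.2.** *Let $\{\mathcal E\}$ be a bounded family on $Y_0$.*

*(a) If the stalks at one closed point have weights in $I$, so do the stalks at any other closed point.*

*(b) If the stalks have weights $\geq a$, then the groups $H^i(Y,\mathcal E)$ have weights $\ge a+i$.*

*(c) The irreducible representations $\mathcal E$ of $\mathrm{Weil}$ with $\dim\mathcal E\le n$ and $\det\mathcal E(\phi)^{n!}=1$ form a bounded family on $X_0$ with stalks of weight $0$.*

### 3.2. Proof of Proposition 3.1.2

**3.2.1.** Suppose first that $Y$ is an affine curve. After a fixed extension of the ground field, all irreducible constituents are geometrically irreducible. By Corollary 1.1.4(b) they have the form $\bar\sigma\otimes b^{\deg}$, with $\sigma$ in one of finitely many compatible systems. The Frobenius eigenvalues of these systems are Weil numbers of weight $0$ [Laf, VII.6]. So the stalks at a given point have weights in $I$ if and only if the scalars $b$ do. This proves (a) for curves. The general case follows by joining two points by a chain of curves.

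For (b) on a curve, we may work with the constituents. If $\bar\sigma$ is geometrically trivial, take $\sigma$ trivial. Otherwise $H^0(Y,\bar\sigma)=0$. In both cases $H^1(Y,\sigma)$ is free, with reduction $H^1(Y,\bar\sigma)$. Its eigenvalues are determined by the $L$-function of $\sigma^\vee$, so they lie in a finite set independent of $\ell$. They are units away from $p$, and they have weights $\geq1$ by [De2].

**3.2.2.** We prove (b) in general by induction on $\dim Y$. By purity, a smooth stratum $Y'$ of codimension $c$ contributes $H^{i-2c}(Y',\mathcal E)(-c)$, which has weights $\geq a+i$. So we may shrink $Y$. Discarding the primes that divide the degree, we may also pass to a finite étale cover. Thus we may assume that all $\mathcal E$ are tame, and that there is an elementary fibration $u:Y\to S$ in affine curves (SGA 4, XI.3.3).

By tameness, the sheaves $R^ju_*\mathcal E$ are lisse, commute with base change, and have bounded rank. Their stalks have weights $\geq a+j$ by 3.2.1. By induction and the Leray spectral sequence, it remains to show that they become tame on a fixed cover.

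Let $S'\to S$ be a finite étale cover that splits the divisor at infinity and the $N$-torsion of the relative Jacobian, for some $N\geq3$ prime to $p$. Pull back to a curve in $S'$, and consider a boundary point of that curve. There the family has a regular semi-stable model in which the sections at infinity are disjoint. The sheaf $\mathcal E$ is tame along the resulting normal crossings divisor [KS]. So it is a Kummer étale local system on a log smooth model. Wild inertia acts trivially on its nearby cycles [Na], and hence on $R^ju_*\mathcal E$.

**3.2.3.** For (c), restrict to $\mathrm{Weil}_1$ (see 0.4.3), after extending the ground field of $C_0$ by degree $n!$. Then $\mathcal E$ is a sum of conjugate, geometrically irreducible representations $\mathcal E_i$.

By class field theory, the geometric part of $\mathrm{Weil}_1^{ab}$ has finite order $e$. The characters $(\det\mathcal E_i)^e$ factor through the degree and are conjugate, so they are equal. Their product is $(\det\mathcal E)^e$, which has bounded order. Hence each $\det\mathcal E_i$ has bounded order. Writing $\mathcal E_i=\bar\sigma\otimes b^{\deg}$, we find that $b$ is a root of unity of bounded order. ∎

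## 4. A local contraction

We can now prove the integral form of [GLR, Theorem 3.7.2].

### 4.1. Statement of the result

**Theorem 4.1.1.** *For all but finitely many $\ell$, the algebra $\mathrm{Exc}_{\mathbb Z_\ell}$ is concentrated in degree $0$, equals $\mathrm{Exc}^{cl}_{\mathbb Z_\ell}$, and is flat over $\mathbb Z_\ell$. For $k=\overline{\mathbb F}_\ell$ and $k=\overline{\mathbb Q}_\ell$, the maps*
$$\mathrm{Exc}_{\mathbb Z_\ell}\otimes k\to\mathrm{Exc}_k\to R\Gamma(Z_k^0/G,\mathcal O)\leftarrow\prod_\alpha\mathcal O(\mathsf F_\alpha)^{G_\alpha}$$
*are isomorphisms, and the groups $G_\alpha$ are smooth and reductive. In particular, both geometric fibers are finite products of normal domains.*

**4.1.2.** We may assume $G\subset SL_n$, so that $Z$ is closed in $\mathbb M=M_n^{r+1}$. Put $V=k^n$. We discard finitely many primes so that the following hold. They all hold in characteristic zero.

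- The centralizer in $G_k$ of any $(r+1)$-tuple is smooth, with component group of order prime to $\ell$. This follows by constructibility from the universal centralizer over $\mathbb Z$.
- Every $G$-completely reducible subgroup acts semi-simply on $V$ [Se, Sect. 5].
- The group $G_k$ is the stabilizer in $GL(V)$ of a fixed finite set of tensors, and $\mathfrak g$ is a direct summand of $\operatorname{End}(V)$.
- The module $\mathbb M_k$ is semi-simple under the stabilizer of any point of $Z_k$ with closed orbit [Ja2]. Hence such points have étale slices [BR, Sect. 7].

### 4.2. The cocharacter

**Proposition 4.2.1.** *Let $k=\overline{\mathbb Q}_\ell$, or $k=\overline{\mathbb F}_\ell$ with $\ell$ outside a finite set. Let $\rho\in Z(k)$ be semi-simple, with stabilizer $H$. There is a central cocharacter $w:\mathbb G_m\to H$ whose action on the kernel and cokernel of $\mathrm{Fr}-1$ on $H^i(X,\mathfrak g_\rho)$ is trivial for $i=0$, and has negative weights for $i>0$.*

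*Proof.* To an irreducible summand $\mathcal E\subset V$ attach the scalar $\det\mathcal E(\phi)^{n!/\dim\mathcal E}$. Group the summands according to this scalar. This gives a decomposition $V=\bigoplus_{j=1}^sV_j$ that is stable under $H$. Let $b_j$ be an $n!$-th root of the scalar of $V_j$, and put $b=(b_j)$. Then $V_j\otimes b_j^{-\deg}$ is a sum of representations as in Proposition 3.1.2(c).

Consider $\operatorname{End}(V)$ and the tensor spaces containing the tensors that define $G$. They decompose under $\mathbb G_m^s$ according to characters $\xi$ in a finite set. The $\xi$-component is $\xi(b)^{\deg}\otimes\mathcal E_\xi$.

Suppose $k=\overline{\mathbb F}_\ell$. As $\ell$ and $\rho$ vary, the $\mathcal E_\xi$ form a bounded family with stalks of weight $0$. By Proposition 3.1.2, the eigenvalues on $H^i(X,\mathcal E_\xi)$ are reductions of Weil numbers $\beta$ in a fixed finite set. These can be chosen with $\operatorname{wt}(\beta)\geq i$. For $i=0$ they can be chosen of weight $0$, since $H^0$ embeds in a stalk.

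Consider the linear equations for $w\in\mathbb Q^s$:
$$\langle\xi,w\rangle=-\operatorname{wt}(\beta)\quad\text{for all }(\xi,\beta)\text{ with }\xi(b)\bar\beta=1.\tag{4.1}$$
Only finitely many systems arise in this way. For each inconsistent one, choose integers $c_\nu$ with $\sum c_\nu\xi_\nu=0$ and $\sum c_\nu\operatorname{wt}(\beta_\nu)\ne0$. Then $\prod\beta_\nu^{c_\nu}-1$ is a nonzero algebraic number whose reduction vanishes. This happens for only finitely many $\ell$, which we discard.

Solve (4.1) and clear denominators by a positive integer. This gives $w:\mathbb G_m\to GL(V)$. If $\mathrm{Fr}$ has eigenvalue $1$ on $H^i$ of the $\xi$-component, then $\langle\xi,w\rangle=0$ for $i=0$ and $\langle\xi,w\rangle<0$ for $i>0$.

The case $i=0$ shows that $w$ fixes the defining tensors, so $w$ lands in $G$. It commutes with $\rho$ and with $H$, because both preserve the $V_j$. The assertion on $\mathfrak g$ follows from that on $\operatorname{End}(V)$.

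For $k=\overline{\mathbb Q}_\ell$, the bounds on weights are given by [Laf] and [De2], as in [GLR]. The system (4.1) has the real solution $w_j=2\log_q|b_j|$, for any embedding of $k$ in $\mathbb C$. So it has a rational solution, and we conclude in the same way. ∎

### 4.3. Proof of Theorem 4.1.1, Step 1: the fibers

**4.3.1.** Fix $w$ for one point $\rho$ of each closed orbit. By (2.1), $H^j(\mathrm T_\rho)$ has negative weights for $j\geq1$. The space $H^0(\mathrm T_\rho)$ has weights $\le0$, and its weight zero part is $H^0(X,\mathfrak g_\rho)_{\mathrm{Fr}}$.

Let $Y\subset Z_k$ be the intersection of $Z_k$ with an étale slice in $\mathbb M_k$ at $\rho$. Then $Y$ is affine and $H$-stable, with $T_\rho Y=H^0(\mathrm T_\rho)$. The stack $Y/H$ is the base change of $Z_k/G$ to an étale neighborhood of the image of $\rho$ in $\mathbb M_k/\!/G$. Let $\mathfrak m$ be the ideal of $\rho$ in $\mathcal O(Y)$.

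Call an equivariant coherent sheaf on $Z_k$ *positive* if its fiber at each such $\rho$ has positive $w$-weights.

**Lemma 4.3.2.** *If $M'$ is an equivariant subquotient of a positive sheaf $M$, then $H^i(G,M')=0$ for all $i\ge0$.*

*Proof.* By flat base change, we may work on $Y/H$. The modules $\mathfrak m^dM/\mathfrak m^{d+1}M$ have positive weights. So every element of weight $\le0$ lies in $\bigcap_d\mathfrak m^dM$ and vanishes near $\rho$.

These elements generate a submodule, which is $H$-stable because $w$ is central. Its support is closed, invariant, and misses $\rho$. So we can remove it by inverting an invariant function that does not vanish at $\rho$. Then $M$, and with it $M'$, has only positive weights. A module on which a central $\mathbb G_m$ has no invariants has no $H$-cohomology. ∎

**4.3.3.** We claim that the ideal of $Z_k^0$ is positive.

Since $Z_k^0$ is smooth, so is $Y^0=Y\cap Z_k^0$. Its tangent space at $\rho$ is $(\operatorname{Lie}G_\alpha)_{\mathrm{Fr}}$, the weight zero part of $T_\rho Y$. Consider the surjections
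$$\operatorname{Sym}(T_\rho^*Y)\to\operatorname{gr}_{\mathfrak m}\mathcal O(Y)\to\operatorname{gr}_{\mathfrak m}\mathcal O(Y^0).$$
Their composite is bijective in weights $\le0$. So an element of weight $\le 0$ in the ideal of $Y^0$ lies in $\bigcap_d\mathfrak m^d$ and vanishes near $\rho$. This proves the claim.

**4.3.4.** We claim that $\pi_j(\mathcal R\otimes^Lk)$ is positive for $j\geq1$.

Choose $w$-homogeneous functions on $\mathbf Z_k$ that vanish at $\rho$ and give a basis of the cotangent space of its orbit. Let $\mathbf Y$ be their derived zero locus. The map $\mathbf Y\to\mathbf Z_k/G$ is smooth at $\rho$, so we may compute the fibers of the homotopy sheaves on $\mathbf Y$. The cotangent complex of $\mathbf Y$ at $\rho$ has $\pi_j=H^j(\mathrm T_\rho)^*$ for $j\geq0$.

Take a minimal model of the completion of $\mathbf Y$ at $\rho$. It can be chosen homogeneous, as $\mathbb G_m$ is linearly reductive. It is obtained from the power series ring on $H^0(\mathrm T_\rho)^*$ by attaching $j$-cells indexed by a basis of $H^j(\mathrm T_\rho)^*$, for $j\geq1$. The variables have weights $\geq0$ and the cells have weights $>0$. So attaching the cells does not change the part of weight $\le0$, and this part has no higher homotopy. The claim follows.

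**4.3.5.** We also have $H^i(G_\alpha,\mathcal O(\mathsf F_\alpha))=0$ for $i>0$. Indeed, the order of $\pi_0(G_\alpha)$ is invertible in $k$. Each component of $\mathsf F_\alpha$ is a copy of $G_\alpha^\circ$ with a twisted conjugation action. Its ring of functions is filtered by tensor products of two dual Weyl modules, and these are acyclic [Ja1, II.4.13, II.4.20].

Combining 4.3.2–4.3.5, we obtain
$$H^i\big(G,\pi_j(\mathcal R\otimes^Lk)\big)=\begin{cases}\prod_\alpha\mathcal O(\mathsf F_\alpha)^{G_\alpha}&i=j=0,\\0&\text{otherwise.}\end{cases}\tag{4.2}$$
Passing to the limit over the Postnikov tower proves the last two isomorphisms of the theorem.

### 4.4. Step 2: passage to $\mathbb Z_\ell$

Let $k=\overline{\mathbb F}_\ell$. For $j\geq1$ there is an exact sequence
$$0\to\pi_j\mathcal R\otimes k\to\pi_j(\mathcal R\otimes^Lk)\to(\pi_{j-1}\mathcal R)[\ell]\otimes k\to0.$$
By Lemma 4.3.2, the outer terms have no $G$-cohomology in any degree. So for $j\geq1$, multiplication by $\ell$ is bijective on $H^i(G,\pi_j\mathcal R)$. These groups vanish rationally by (4.2), so they vanish.

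Since $(\pi_0\mathcal R)[\ell]$ has no cohomology, there is a long exact sequence
$$\cdots\to H^i(G,\mathcal O(Z))\xrightarrow{\ \ell\ }H^i(G,\mathcal O(Z))\to H^i(G,\mathcal O(Z)/\ell)\to\cdots.$$
It shows that $\mathcal O(Z)^G$ is torsion-free. With (4.2), it shows that the torsion group $H^i(G,\mathcal O(Z))$ is $\ell$-divisible for $i>0$. But this group is a finitely generated $\mathcal O(Z)^G$-module [vdK]. So it is killed by a power of $\ell$, and it vanishes.

Thus $\mathrm{Exc}_{\mathbb Z_\ell}=\mathcal O(Z)^G$, and its reduction is $(\mathcal O(Z)/\ell)^G$. This proves Theorem 4.1.1. ∎

### 4.5. The exceptional primes

**4.5.1.** Let $X_0=X_0'$ be a projective curve of positive genus, and $G=\mathbb G_m$. Then $H^0(\mathrm{Exc}_{\mathbb Z_\ell})=\mathbb Z_\ell[\operatorname{Pic}(X_0)]$. If $\ell$ divides the class number, the special fiber is not reduced, whereas $Z_k^0$ is. So the restriction theorem fails modulo $\ell$. Any $\ell\neq p$ occurs in this way after enlarging $\mathbb F_q$.

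**4.5.2.** Flatness can fail too. For $\ell\geq7$, choose a smooth projective $X_0$ with $\pi_1(X_0)=SL_2(\mathbb F_\ell)\times\widehat{\mathbb Z}$ [Ru], and let $G=GL_2$. Every two-dimensional representation of $SL_2(\mathbb F_\ell)$ in characteristic zero is trivial. So $\operatorname{tr}\rho(-1)-2$ is a torsion element of $\mathrm{Exc}^{cl}_{\mathbb Z_\ell}$. It is nonzero at the tautological representation.

## 5. Integrality and independence of $\ell$

In this section we treat all primes $\ell\ne p$ together.

### 5.1. The model over $\mathbb Z[1/p]$

**5.1.1.** By [GLR, Theorem 5.1.2], there is a canonical $\mathbb Q$-algebra $\mathrm{Exc}_{\mathbb Q}$, containing the Hecke operators, whose base change to each $\overline{\mathbb Q}_\ell$ is the excursion algebra. This applies with our ramification bound, because tameness on $X'$ is the same for all members of a compatible system [De1, 9.8].

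The identification descends to $\mathbb Q_\ell$. Indeed, the Galois action in [Dr] is characterized by fixing the Frobenius classes, and the natural action of $\operatorname{Gal}(\overline{\mathbb Q}_\ell/\mathbb Q_\ell)$ fixes them. Define
$$\mathrm{Exc}_{\mathbb Z[1/p]}=\Big\{(a,(a_\ell))\in\mathrm{Exc}_{\mathbb Q}\times\prod_{\ell\ne p}\mathrm{Exc}^{cl}_{\mathbb Z_\ell}\ :\ a=a_\ell\text{ in }\mathrm{Exc}_{\mathbb Q_\ell}\text{ for all }\ell\Big\}.$$
This is an algebra over $\mathcal H_X$ with coefficients in $\mathbb Z[1/p]$.

**Theorem 5.1.2.** *For every $\ell\ne p$ we have $\mathrm{Exc}_{\mathbb Z[1/p]}\otimes\mathbb Z_\ell\simeq\mathrm{Exc}^{cl}_{\mathbb Z_\ell}$. The algebra $\mathrm{Exc}_{\mathbb Z[1/p]}$ is finite over each $\mathcal H_x$.*

*Proof.* Fix $x$. By Theorem 2.3.2(a) and descent, $\mathrm{Exc}_{\mathbb Q}$ is spanned over $\mathbb Q$ by a subalgebra $\mathcal N$ that is finite over $\mathcal H_x$. Its generic fiber is reduced, so $\mathcal N/\ell$ is reduced for almost all $\ell$.

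A flat $\mathbb Z_\ell$-algebra with reduced special fiber is integrally closed in its generic fiber: if $a/\ell$ is integral, then $a$ is nilpotent modulo $\ell$. By Theorems 2.3.2 and 4.1.1, there is therefore an integer $M$ prime to $p$ with the following property. For $\ell\nmid pM$, both $\mathcal N\otimes\mathbb Z_\ell$ and $\mathrm{Exc}^{cl}_{\mathbb Z_\ell}$ are the integral closure of $\mathcal H_x\otimes\mathbb Z_\ell$ in $\mathrm{Exc}_{\mathbb Q_\ell}$. In particular they are equal. Hence
$$\mathrm{Exc}_{\mathbb Z[1/p]}=\mathcal N[1/M]\underset{\prod_{\ell\mid M}\mathrm{Exc}_{\mathbb Q_\ell}}{\times}\prod_{\ell\mid M}\mathrm{Exc}^{cl}_{\mathbb Z_\ell}.$$

Apply formal gluing of modules along the flat map $\mathbb Z[1/p]\to\prod_{\ell\mid M}\mathbb Z_\ell$. It shows that the base changes of this fiber product to $\mathbb Z[1/pM]$ and to $\prod_{\ell\mid M}\mathbb Z_\ell$ are its two factors. This gives the first assertion. The second follows by faithfully flat descent. ∎

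### 5.2. The Hecke subalgebra on an affine curve

The torsion of 4.5.2 does not occur among Hecke operators on an affine curve, even at the exceptional primes.

**Theorem 5.2.1.** *Let $X$ be an affine curve and $G=GL_n$. For every $\ell\ne p$, the image of $\mathcal H_X$ in $\mathrm{Exc}^{cl}_{\mathbb Z_\ell}$ is torsion-free and reduced.*

*Proof.* The generic fiber is reduced, so it suffices to exclude torsion. We may extend scalars to $O$. Let $h\in\mathcal H_X$ have torsion image. Then $h$ vanishes at all points of $Z$ of characteristic zero. By Krull's intersection theorem, it is enough to show that $\theta_E(h)=0$ for each point $E$ with values in a finite local ring $B$.

By (1.1), $\theta_E$ factors through the image $\mathbb T'$ of $\mathcal H_X$ in $\widetilde{\mathbb T}$. So it factors through the localization of $\mathbb T'$ at a maximal ideal $\mathfrak n$.

Consider a factor of $\widetilde{\mathbb T}$ that survives localization at $\mathfrak n$. It has a maximal ideal above $\mathfrak n$. So the corresponding $\bigoplus\bar\sigma_j$ has the same geometric semi-simplification as the reduction of $E$. In particular the $\sigma_j$ are tame on $X'$. Thus the family $\bigoplus\sigma_j\otimes z_j^{\deg}$ maps to $Z$, and $h$ vanishes on this factor.

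It follows that $h=0$ in $\mathbb T'_{\mathfrak n}\subset\widetilde{\mathbb T}_{\mathfrak n}$, and so $\theta_E(h)=0$. ∎
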